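\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ok}{\mathcal{O}_k}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\norm}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Counting points on toric varieties over all quadratic fields}
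\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove Manin's conjecture for smooth complete split toric varieties with a power saving error term that depends on the number field only through its degree. If three independent characters have only simple zeros and poles, then outside an explicit degenerate locus the errors can be summed over all quadratic fields. This gives Manin's conjecture for the symmetric square of every split toric Fano variety of dimension $3\le n\le 7$, and of every dimension $n\geq3$ under Ewald's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT} predicts that, outside a thin set, a Fano variety $X$ of Picard rank $r$ over a number field $k$ has asymptotically $C_{X,k}B(\log B)^{r-1}$ rational points of anticanonical height at most $B$. The value of $C_{X,k}$ was predicted by Peyre \cite{Pey}.

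For toric varieties over a fixed field the problem is well understood. Batyrev and Tschinkel \cite{BT} settled the projective case by harmonic analysis, and Chambert-Loir and Tschinkel \cite{CLT} obtained a power saving. Salberger \cite{Sal} gave a proof over $\Q$ by universal torsors, which de la Bret\`eche \cite{Bre} refined to a power saving. Pieropan \cite{Pie} extended Salberger's proof to imaginary quadratic fields. Her theorem applies to smooth complete split toric varieties with globally generated anticanonical sheaf. Its error term is $O(B(\log B)^{r-2+1/f+\ve})$, where $f$ is an integer attached to the fan. For later developments see \cite{PS, TTT}. In these results the error term is allowed to depend on $k$.

That dependence is the main issue if one wants to count all imaginary quadratic points of $X$, or all quadratic points, that is, rational points of $\Sym^2X$. Schmidt \cite{Sch} solved this problem for projective spaces (see \cite{Wid} for higher degrees), and Le Rudulier \cite{LeR} for $\mathbb P^1\times\mathbb P^1$. Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR} treated a family of non-split quadric surfaces. They also summed Peyre's constants over quadratic fields in general, and they point to estimates uniform in the field as the missing ingredient.

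\bigskip

We supply such estimates. Throughout, $X$ is a smooth complete toric variety over $\Q$ of dimension $n$ and Picard rank $r$, with split open torus $T$. No positivity is assumed. Let $H$ be the toric anticanonical height relative to $k$ (see Section~\ref{sec:heights}), and let $\cN_k(B)$ be the number of $x\in T(k)$ with $H(x)\le B$.

\begin{teo}\label{thm:uniform}
For every $d\geq1$ there is $\delta>0$ such that, for all number fields $k$ of degree $d$ and all $B\geq1$,
\[
\cN_k(B)=BP_k(\log B)+O_{X,d}(B^{1-\delta}).
\]
Here $P_k$ is a polynomial of degree $r-1$ whose leading coefficient is Peyre's constant $C_{X,k}$.
\end{teo}

The point of Theorem~\ref{thm:uniform} is that the implied constant does not depend on $k$. Our main result gives a bound of the same shape for the sum of the errors over all quadratic fields.

We call a character of $T$ \emph{reduced} if its zeros and poles on $X$ are all simple. Given linearly independent reduced characters $m_1,m_2,m_3$, put
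\[
\cM:=\{a_1m_1+a_2m_2+a_3m_3: a\in\Z^3,\ 0<\max|a_i|\le2\}.
\]
A point $x\in T(k)$ is \emph{degenerate} if $x^m\in\Q$ for some $m\in\cM$. Let $\cN^\circ_k(B)$ be the number of nondegenerate $x\in T(k)$ with $H(x)\le B$.

\begin{teo}\label{thm:main}
Assume that $X$ has three linearly independent reduced characters. Then there are $\delta>0$ and polynomials $P_k^\circ$ of degree $r-1$ with leading coefficient $C_{X,k}$ such that, for all $B\ge1$,
\[
\sum_{[k:\Q]=2}\bigl|\cN_k^\circ(B)-BP^\circ_k(\log B)\bigr|\ll B^{1-\delta}.
\]
The series $\sum_kP_k^\circ$ converges absolutely, coefficient by coefficient.
\end{teo}

Thus the asymptotic formula can be summed over any set of quadratic fields, for instance the imaginary ones. The dimension $n\geq3$ is best possible. Indeed, the conclusion forces $\sum_kC_{X,k}$ to converge, and by \eqref{eq:constant} below this sum diverges for $n\le2$. Some points must be removed: on $(\mathbb P^1)^3$ there are $\gg B^{3/2}$ quadratic points $(x,1,1)$ of height at most $B$.

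The hypothesis holds, for example, if $n\geq3$ and the rays are generated by images of $0/1$-vectors in $\Z^{n+1}/\Z(1,\dots,1)$, as for the Losev--Manin spaces. It passes to the product of $X$ with any smooth complete split toric variety. Ewald \cite{Ewa} conjectured that every smooth toric Fano variety has a basis of reduced characters. \O bro \cite[p.~67]{Obr} verified this for $n\le7$, and Crespo, Pelayo and Santos \cite{CPS} proved it for deeply monotone polytopes in all dimensions.

Let $U\subseteq\Sym^2T$ be the dense open set of pairs $\{x,x'\}$ with $x^m\ne x'^m$ for all $m\in\cM$. Let $Z\subseteq U(\Q)$ be the thin set of pairs of rational points. The elements of $U(\Q)\smallsetminus Z$ are the pairs of conjugate nondegenerate quadratic points, and $H$ is an anticanonical height on them. Theorem~\ref{thm:main} therefore gives Manin's conjecture for $\Sym^2X$ in the following form.

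\begin{cor}\label{cor:sym}
Let $X$ be a smooth split toric Fano variety of dimension $3\le n\le7$, or any variety as in Theorem~\ref{thm:main}. Then
\[
\#\{y\in U(\Q)\smallsetminus Z:H(y)\le B\}=BP(\log B)+O(B^{1-\delta}),
\]
where $P$ has degree $r-1$ and leading coefficient $\frac12\sum_{[k:\Q]=2}C_{X,k}$. If Ewald's conjecture holds, the same is true for all smooth split toric Fano varieties of dimension $n\geq3$.
\end{cor}

We expect a statement like Theorem~\ref{thm:main} for every $X$ with $n\geq3$, but we have not been able to remove the hypothesis on characters. We do not treat the sum over fields for surfaces, where an extra factor $\log B$ is expected \cite{BDLPR}.

The leading constant is
\begin{equation}\label{eq:constant}
C_{X,k}=\alpha(X)\,\kappa_k\,\varrho_k^{\,r}\left(\frac{2^{r_1}(2\pi)^{r_2}}{|\Delta_k|^{1/2}}\right)^{n}(\#\Sigma_{max})^{r_1+r_2}.
\end{equation}
Here $\alpha(X)$ is Peyre's effective cone constant, $\varrho_k$ is the residue of $\zeta_k$ at $1$, $(r_1,r_2)$ is the signature of $k$, $\Sigma_{max}$ is the set of maximal cones, and $\kappa_k=\prod_\p(1-\norm\p^{-1})^r\,\#X(\mathbb F_\p)\,\norm\p^{-n}\asymp1$.

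In Section~\ref{sec:heights} we attach to a point the ideals generated by its universal torsor coordinates. Section~\ref{sec:poisson} treats fields whose discriminant is at most a small power of $B$, using the Poisson formula as in \cite{BT, CLT}. The core of the paper is Section~\ref{sec:large}, which shows that quadratic fields of larger discriminant contribute little. There a point is encoded by thirteen ideals subject to three relations in the class group. Depending on the sizes of these ideals, we either count ideals in prescribed classes, or we eliminate the discriminant and count points on conics. The two ranges are combined in Section~\ref{sec:proofs}, and Section~\ref{sec:peyre} identifies the leading terms.

\subsection{Notation}
For a number field $k$ of degree $d$ we write $\Ok$, $\Delta_k$, $\Cl_k$, $h_k$, $R_k$ and $w_k$ for the ring of integers, discriminant, class group, class number, regulator and number of roots of unity. The set of infinite places is $\Omega_\infty$, and $\norm$ is the norm to $\Q$. For a place $\nu$ above $v$ we put $|\cdot|_\nu=|N_{k_\nu/\Q_v}(\cdot)|_v$.

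Implied constants may depend on $X$, $d$, $\ve$ and on the chosen characters or subtorus. Except in Section~\ref{sec:peyre}, they never depend on $k$. The same holds for the positive exponents $A,c,\delta$, which may change from line to line. We often use that $k$ has $O(j^\ve)$ ideals of norm $j$.

\section{Torsor coordinates and heights}\label{sec:heights}

Let $M$ and $T_*$ be the lattices of characters and cocharacters of $T$. The fan of $X$ has $N=n+r$ rays $\rho$, with primitive generators $n_\rho$. Every $u\in T_{*\R}$ is uniquely a sum $\sum_\rho\varphi_\rho(u)n_\rho$ with nonnegative coefficients supported on a cone. The function $\varphi:=\sum_\rho\varphi_\rho$ is Lipschitz, takes integer values on $T_*$, and satisfies $\varphi(u)\asymp|u|$. A character $m$ is reduced if and only if $|\langle m,u\rangle|\le\varphi(u)$ for all $u$.

For $x\in T(k)$ define $\ell_\nu(x)\in T_{*\R}$ by $\langle m,\ell_\nu(x)\rangle=-\log|x^m|_\nu$. The height is
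\[
H(x):=\exp\sum_\nu\varphi(\ell_\nu(x)).
\]
This is the height of \cite{BT, Sal}, and hence the one used in \cite{Pie}. We put
\[
\fa_\rho(x):=\prod_\p\p^{\varphi_\rho(\ell_\p(x))/\log\norm\p},\qquad \fn(x):=\prod_\rho\norm\fa_\rho(x).
\]
The $\fa_\rho(x)$ are integral ideals, and
\begin{equation}\label{eq:torsor}
x^m\Ok=\prod_\rho\fa_\rho(x)^{\langle m,n_\rho\rangle},\qquad
H(x)=\fn(x)\exp\sum_{\nu\in\Omega_\infty}\varphi(\ell_\nu(x)).
\end{equation}

\begin{lem}\label{lem:lattice}
Let $\fc$ be a fractional ideal, let $R_\nu>0$ for $\nu\in\Omega_\infty$, and put $V=\prod_\nu R_\nu/\norm\fc$. There are $O(V|\Delta_k|^{-1/2}+V^{1-1/d})$ nonzero $\xi\in\fc$ with $|\xi|_\nu\le R_\nu$ for all $\nu\in\Omega_\infty$. In particular, an ideal has $O(1)$ generators for which every $\log|\xi|_\nu$ lies in a given interval of bounded length.
\end{lem}
\begin{proof}
Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $\fc$ for this convex body. Then $\prod\lambda_i\asymp|\Delta_k|^{1/2}/V$ by Minkowski's theorem, and $\lambda_1^dV\geq1$ because $|\norm\xi|\geq\norm\fc$. We may assume $\lambda_1\le1$. The number of points is $\ll\prod\max\{1,\lambda_i^{-1}\}$. This gives the first term if $\lambda_d\le1$, and the second otherwise.
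\end{proof}

\begin{lem}\label{lem:trivial}
For every integer $j$ there are $O(B^\ve)$ points $x\in T(k)$ with $H(x)\le B$ and $\fn(x)=j$. Moreover,
\[
\cN_k(B)\ll B^{1+\ve}\bigl(|\Delta_k|^{-1/2}+B^{-1/(2Nd)}\bigr).
\]
\end{lem}
\begin{proof}
At the cost of a factor $B^\ve$ we confine each $\ell_\nu(x)$, $\nu\in\Omega_\infty$, to a unit cube. By \eqref{eq:torsor} and Lemma~\ref{lem:lattice}, the ideals $\fa_\rho$ then determine $x$ up to $O(1)$ choices. This proves the first claim.

For the second we may now assume $\fn(x)>B^{1/2}$. Then $V/2<\norm\fa_\rho\le V$ for some $\rho$ and some power of two $V\geq B^{1/(2N)}$. There are $O(B^{1+\ve}/V)$ choices for the other ideals. Take $m$ with $\langle m,n_\rho\rangle=1$. The number $x^m$ determines $\fa_\rho$ and lies in $\fc=\prod_{\rho'\neq\rho}\fa_{\rho'}^{\langle m,n_{\rho'}\rangle}$. By Lemma~\ref{lem:lattice} it takes $O(V|\Delta_k|^{-1/2}+V^{1-1/d})$ values.
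\end{proof}

\section{Fields of small discriminant}\label{sec:poisson}

\subsection{Cosets of subtori}
We obtain our polynomials by gluing local approximations.

\begin{lem}\label{lem:glue}
Let $f:[0,\infty)\to\R$. Suppose that for each integer $j\geq0$ there is a polynomial $Q_j$ of degree $<b$ with $|f-Q_j|\le Ke^{-\delta j}$ on $[j,j+2]$. Then $f(L)=Q(L)+O_{b,\delta}(Ke^{-\delta L})$ for a polynomial $Q$ of degree $<b$.
\end{lem}
\begin{proof}
The polynomial $Q_{j+1}-Q_j$ is $O(Ke^{-\delta j})$ on $[j+1,j+2]$. Hence it is $O(Ke^{-\delta j}(1+|L-j|)^b)$ at every $L$. So $Q=\lim Q_j$ exists, and the estimate follows by summing over $j\geq\lfloor L\rfloor$.
\end{proof}

\begin{prop}\label{prop:coset}
Let $S\subseteq T$ be a subtorus, let $\gamma\in T(k)$, and put $K=|\Delta_k|H(\gamma)$. There is a polynomial $P_{\gamma S}$ of degree $<N$ such that, for $B\geq1$,
\[
\#\{x\in\gamma S(k):H(x)\le B\}=BP_{\gamma S}(\log B)+O(K^AB^{1-\delta}).
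\]
\end{prop}
\begin{proof}
\emph{Characters.} Give $\Div:=\bigoplus_\p\Z\log\norm\p\oplus\R^{\Omega_\infty}$ the product of the counting and Lebesgue measures, and let $\deg$ be the sum of the coordinates. Let $\Pic$ be the quotient of $\Div$ by the vectors $(-\log|\xi|_\nu)_\nu$, $\xi\in k^\times$. Its degree zero part $\Pic^0$ is compact of volume $h_kR_k$. The section $t\mapsto([k_\nu:\R]t/d)_{\nu\in\Omega_\infty}$ identifies $\Pic$ with $\Pic^0\times\R$.

A character $\psi$ of $\Pic^0$ is thus an unramified Hecke character, and $L(\cdot,\psi)$ is entire unless $\psi=1$. Let $|\psi|$ be the length of the frequency of $\psi$ on $\R^{\Omega_\infty}$. These frequencies run $h_k$ times through the dual of the unit lattice. Nonzero vectors of the unit lattice have length $\gg1$, so its dual has covering radius $O(1)$. Therefore
\begin{equation}\label{eq:characters}
\#\{\psi:|\psi|\le t\}\ll h_kR_k(1+t)^d.
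\end{equation}

\emph{Smoothing.} Let $S_*$ be the cocharacter lattice of $S$ and $s$ its rank. For $u\in\Div\otimes S_*$ put $\Phi(u)=\sum_\nu\varphi(\ell_\nu(\gamma)+u_\nu)$ and $F(L,u)=e^{-L}\mathbf 1_{\Phi(u)\le L}$. Our counting function is $Bf(\log B)$, where
\[
f(L):=\sum_{x\in S(k)}F(L,(\ell_\nu(x))_\nu).
\]
Fix a smooth probability density $\omega$ supported in the unit ball of $\R\times S_{*\R}^{\Omega_\infty}$. For $0<\lambda\le1$ let $\omega_\lambda$ be its rescaling to radius $\lambda$, and define $f_\lambda$ like $f$ with $F*\omega_\lambda$ in place of $F$. Since $\varphi$ is Lipschitz, there is $C\ll1$ with
\begin{equation}\label{eq:sandwich}
e^{-2C\lambda}f_\lambda(L-C\lambda)\le f(L)\le e^{2C\lambda}f_\lambda(L+C\lambda).
\end{equation}
Fourier inversion on $\R\times(\Pic\otimes S_*)$ gives, for any $z_0>0$,
\begin{equation}\label{eq:poisson}
f_\lambda(L)=\Bigl(\frac{w_k}{h_kR_k}\Bigr)^{s}\sum_\psi\int_{\Re z=z_0}\int_{\Re m=0}
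\frac{e^{zL}\,W_\psi(z,m)Z_\psi(z,m)}{1+z}\,\frac{dm\,dz}{(2\pi i)^{s+1}}.
\end{equation}
Here $\psi$ runs over the characters of $\Pic^0\otimes S_*$, the variable $m$ lies in $\operatorname{Hom}(S_*,\C)$, and
\begin{align*}
Z_\psi(z,m)&=\int_{\Div\otimes S_*}e^{-(1+z)\Phi(u)-\langle m,\deg u\rangle}\psi(u)\,du,\\
W_\psi(z,m)&=\int\omega_\lambda(t,u)e^{-zt-\langle m,\deg u\rangle}\psi(u)\,dt\,du.
\end{align*}
For bounded real parts, integration by parts shows that
\[
W_\psi(z,m)\ll_j(1+\lambda(|z|+|m|+|\psi|))^{-j}\quad\text{for all }j.
\]

\emph{The Euler product.} Choose $0<\delta_0<1/4$ so small that on the tube $|\Re z|,|\Re m|\le\delta_0$ we have $\Re((1+z)\varphi(u)+\langle m,u\rangle)\geq\frac34\varphi(u)$ for all $u\in S_{*\R}$. Let $\Sigma_S$ be the set of rays with $n_\rho\in S_*$. For $\rho\in\Sigma_S$ put $z_\rho=z+\langle m,n_\rho\rangle$ and $\psi_\rho=\psi(\cdot\otimes n_\rho)$.

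The integral $Z_\psi$ is a product over the places. On the tube, its factor at a prime with $\ell_\p(\gamma)=0$ is
\[
1+\sum_{\rho\in\Sigma_S}\psi_\rho(\p)\norm\p^{-1-z_\rho}+O(\norm\p^{-3/2}).
\]
There are $O(1+\log H(\gamma))$ other places, and the factor at each of them is $\ll\exp O(\varphi(\ell_\nu(\gamma)))$. So $Z_\psi$ is $\prod_{\rho\in\Sigma_S}L(1+z_\rho,\psi_\rho)$ times a function that is holomorphic and $O(H(\gamma)^A)$ on the tube. By the convexity bound \cite[Chapter 5]{IK},
\begin{equation}\label{eq:G}
Z_\psi=G_\psi\prod_{\rho\in\Sigma_S}z_\rho^{-1},\qquad G_\psi\ll\bigl(K(1+|z|+|m|+|\psi|)\bigr)^A,
\end{equation}
with $G_\psi$ holomorphic on the tube.

\emph{Moving the contour.} Differentiate \eqref{eq:poisson} $N$ times in $L$, which introduces a factor $z^N$. If $0$ lies in the convex hull of $\{n_\rho:\rho\in J\}$, then $z$ is a convex combination of the $z_\rho$ with $\rho\in J$. Using this repeatedly, we write $z^N/\prod_{\rho\in\Sigma_S}z_\rho$ as a linear combination of terms $z^j/\prod_{\rho\in J}z_\rho$ with $j\geq0$, in which the convex hull of $\{n_\rho:\rho\in J\}$ avoids $0$.

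For each such $J$ choose $v_J$ with $\langle v_J,n_\rho\rangle\geq2$ for all $\rho\in J$. In the corresponding term we move $(\Re z,\Re m)$ along the segment from $(\delta_0/2,0)$ to $(-\delta_1,\delta_1v_J)$, where $\delta_1>0$ is small. No pole is met, because $\Re z_\rho>0$ on this segment for $\rho\in J$. With \eqref{eq:characters} and \eqref{eq:G} we obtain
\[
f_\lambda^{(N)}(L)\ll(K/\lambda)^Ae^{-\delta_1L}.
\]

Given an integer $j\geq0$, take $\lambda=e^{-\delta_1j/(A+1)}$. Let $Q_j$ be the Taylor polynomial of $f_\lambda$ at $j$ of degree $<N$. On $[j-C,j+2+C]$ we have $f_\lambda=Q_j+O(K^A\lambda)$, and $f_\lambda\ll e^{\ve j}$ by Lemma~\ref{lem:trivial}. Hence $Q_j$ and its derivative are $O(K^Ae^{\ve j})$ there. By \eqref{eq:sandwich}, $f=Q_j+O(K^A\lambda e^{\ve j})$ on $[j,j+2]$. Lemma~\ref{lem:glue} completes the proof.
\end{proof}

We write $P_k$ for the polynomial attached to $S=T$ and $\gamma=1$.

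\subsection{Removing the degenerate points}

\begin{prop}\label{prop:degenerate}
Let $X$ be as in Theorem~\ref{thm:main} and let $k$ be quadratic. There is a polynomial $P_k^\circ$ of degree $<N$ with
\[
\cN_k^\circ(B)=BP_k^\circ(\log B)+O(|\Delta_k|^AB^{1-\delta}).
\]
\end{prop}
\begin{proof}
Let $Y\geq1$ and $m\in\cM$. Suppose that $x^m=a/b\in\Q$ in lowest terms, with $|ab|>Y$. If a prime number $l$ divides $ab$, then $\ell_\p(x)\neq0$ for all $\p\mid l$. The exponent of $l$ in $\fn(x)$ is $\gg v_l(ab)$, and it is at least $2$ unless $l\mid\Delta_k$. So $\fn(x)$ has a squarefull divisor of size at least $Y^{2c}/|\Delta_k|$. By Lemma~\ref{lem:trivial} there are $O(|\Delta_k|^{1/2}B^{1+\ve}Y^{-c})$ such points of height at most $B$.

Let $Z_m$ be the set of $x$ with $x^m=a/b$ and $|ab|\le Y$. For nonempty $\cM'\subseteq\cM$, the set $\bigcap_{m\in\cM'}Z_m$ is a union of cosets of $S(k)$, where $S\neq T$ is the identity component of the common kernel of $\cM'$. Fix a subtorus complementary to $S$ and take the coset representatives $\gamma$ in it. Then
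\[
\log H(\gamma)\ll\sum_{m\in\cM'}\sum_\nu\bigl|\log|\gamma^m|_\nu\bigr|\ll\log Y,
\]
so there are $O(Y^A)$ cosets.

By inclusion--exclusion and Proposition~\ref{prop:coset}, the number of degenerate points of height at most $B$ is
\[
BQ_Y(\log B)+O\bigl(|\Delta_k|^A(Y^AB^{1-\delta}+Y^{-c}B^{1+\ve})\bigr).
\]
Here $Q_Y$ is a linear combination of polynomials $P_{\gamma S}$ with $S\neq T$. For $\log B\in[j,j+2]$ take $Y=e^{\delta j/(2A)}$, and apply Lemma~\ref{lem:glue}. Subtracting the result from the formula for $\cN_k(B)$ gives the claim.
\end{proof}

\section{Quadratic fields of large discriminant}\label{sec:large}

In this section $X$ is as in Theorem~\ref{thm:main}, $D\geq1$, and $k$ runs over the quadratic fields with $D\le|\Delta_k|<2D$. We put $\eta:=1/250$.

\begin{prop}\label{prop:large}
We have $\sum_k\cN_k^\circ(B)\ll B^{1+\ve}D^{-\eta}$. The sum vanishes unless $D\ll B$.
\end{prop}

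We embed each $k$ in $\C$, denote its nontrivial automorphism by a bar, and put $\tau(\xi)=\log|\xi/\bar\xi|$. Thus $\tau=0$ on imaginary fields. An integral ideal, or an element of $\Ok$, is \emph{primitive} if no rational prime divides it. If $\xi=(f+y\sqrt{\Delta_k})/2$ is primitive, then
\begin{equation}\label{eq:primitive}
\gcd(y,\norm\xi)=1,\qquad \max\{f^2,\,y^2D\}\le4|\norm\xi|e^{|\tau(\xi)|}.
\end{equation}
The second statement holds because $\max\{|\xi|,|\bar\xi|\}^2=|\norm\xi|e^{|\tau(\xi)|}$.

We use three known results.
\begin{itemize}
\item[(A)] A symmetric convex plane region of area $V$ contains $O(1+V/\det\Lambda)$ primitive vectors of a lattice $\Lambda$. Indeed, either all its lattice points are collinear, or their number is $O(V/\det\Lambda)$.
\item[(B)] We have $\#\Cl_k[2]\ll D^\ve$ by genus theory, and $\sum_k\#\Cl_k[3]\ll D$ by Davenport and Heilbronn \cite{DH}.
\item[(C)] Let $a_1,a_2,a_3$ be nonzero pairwise coprime integers and let $a=|a_1a_2a_3|$. The conic $\sum a_if_i^2=0$ has $O(a^\ve(1+(W_1W_2W_3/a)^{1/3}))$ primitive integer solutions with $|f_i|\le W_i$. This is a special case of a theorem of Browning and Heath-Brown \cite[Theorem 6]{BHB}.
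\end{itemize}

\subsection{One relation in the class group}

\begin{lem}\label{lem:class}
Let $j\in\{1,2,3\}$, let $\fc$ be a fractional ideal, and let $I$ be an interval of bounded length. Consider the primitive ideals $\fb$ of norm at most $V$ such that $\fb^j\fc$ has a generator $\xi$ with $\tau(\xi)\in I$. Their number is $O(\#\Cl_k[j]\,(1+V/\sqrt D))$.
\end{lem}
\begin{proof}
For $j=1$, the generator is a primitive vector of the lattice $\fc$, which has determinant $\asymp\sqrt D\,\norm\fc$. It lies in a centred disc or rectangle of area $O(V\norm\fc)$, so (A) applies.

In general the ideals $\fb$ lie in at most $\#\Cl_k[j]$ classes. Let $\fb_0$ and $\fb=\beta\fb_0$ be solutions in the same class, with generators $\xi_0$ and $\xi$. Then $\beta^j\xi_0/\xi$ is a unit. After multiplying $\beta$ by a unit, we may assume that it belongs to a fixed set of $O(1)$ representatives of the units modulo $j$-th powers. So $\tau(\beta)$ lies in one of $O(1)$ intervals of bounded length. Now apply the case $j=1$ with $\fc=\fb_0^{-1}$.
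\end{proof}

Lemma~\ref{lem:class} saves a full factor $\sqrt D$ only when $V\geq\sqrt D$. The next lemma achieves this saving in every range, on average over $k$. Treating the discriminant as a variable in a norm equation is an idea used for class group torsion in \cite{Sou, HBP}.

For primitive $\xi\in\Ok$ write $|\norm\xi|=c_1c_2^2c_3^3$ with $c_1c_2$ squarefree. Then $c(\xi):=c_1c_2c_3$ divides every integer whose cube is a multiple of $\norm\xi$. Put $\|\xi\|:=c(\xi)e^{|\tau(\xi)|/3}$.

\begin{lem}\label{lem:average}
There are $O((VD)^\ve V\sqrt D)$ pairs $(k,\xi)$ with $\xi\in\Ok\smallsetminus\Z$ primitive and $\|\xi\|\le V$.
\end{lem}
\begin{proof}
Confine $\tau(\xi)$ to a unit interval. Confine $c_1$, $c_2$ and $c_3e^{|\tau(\xi)|/3}$ to dyadic intervals with upper ends $C_1,C_2,C_3$. It suffices to prove the bound $(VD)^\ve C_1C_2C_3\sqrt D$.

Since $\xi$ is primitive, $\xi\Ok=\fc_1\fc_2^2\fc_3^3$ with $\fc_j$ primitive of norm $c_j$. These ideals determine $\xi$ up to $O(1)$ choices. If some $C_j\geq\sqrt D$, choose $k$ and the two other ideals, and count $\fc_j$ by Lemma~\ref{lem:class}. The bound then follows from (B).

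Assume now that all $C_j<\sqrt D$, and write $\xi=(f+y\sqrt{\Delta_k})/2$. By \eqref{eq:primitive}, $y^2D\le4C_1C_2^2C_3^3$, so $1\le|y|\le2C_2\sqrt D$. Fix $c_1,c_3,y$ and the sign of $\norm\xi$. Then
\[
f^2-\Delta_ky^2=qc_2^2,\qquad q=\pm4c_1c_3^3,
\]
and $(f,c_2)$ determines $(k,\xi)$. We have $\gcd(f,c_2)=1$, because a common prime factor $l$ would make $\xi/l$ integral.

As $y$ is coprime to $c_1c_2c_3$, we have $|f|\equiv\beta c_2\pmod{y^2}$ for one of the $O(|y|^\ve)$ square roots $\beta$ of $q$ modulo $y^2$. So $(|f|,c_2)$ is a primitive vector in one of $O(|y|^\ve)$ lattices of determinant $y^2$. It also satisfies
\[
|c_2|\le C_2,\qquad\bigl||f|-c_2\sqrt{\max\{q,0\}}\bigr|\le|y|\sqrt{2D}.
\]
By (A), each lattice contributes $\ll1+C_2\sqrt D/|y|\ll C_2\sqrt D/|y|$. It remains to sum over $y$, $c_1$ and $c_3$.
\end{proof}

\subsection{Thirteen ideals}
Let $\cP$ contain one vector from each of the $13$ pairs $\pm p$ of nonzero vectors in $\{-1,0,1\}^3$. The \emph{type} of $p$ is the size of its support.

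For $z\in\R^3$ and $s>0$, let $z(s)$ have $i$-th coordinate $\operatorname{sgn}z_i$ if $|z_i|>s$, and $0$ otherwise. Let $\theta_p(z)$ be the measure of $\{s:z(s)=p\}$ minus the measure of $\{s:z(s)=-p\}$. Then
\[
z=\sum_{p\in\cP}\theta_p(z)p,\qquad\sum_{p\in\cP}|\theta_p(z)|=\max_i|z_i|.
\]
The $\theta_p(z)$ are integers if $z\in\Z^3$. Each $\theta_p(z)p_i$ is zero or has the sign of $z_i$. The supports of the $p$ with $\theta_p(z)\ne0$ are nested.

Let $x\in T(k)$ be nondegenerate. Put $x_i=x^{m_i}$, and $x^a=\prod x_i^{a_i}$ for $a\in\Z^3$. We define primitive ideals $\fb_p$ and real numbers $\tau_p$ as follows.
\begin{itemize}
\item At a split prime $\p\bar\p$, let $z_i=v_\p(x_i/\bar x_i)$. The factor of $\fb_p$ is $\p^{\theta_p(z)}$ if $\theta_p(z)\geq0$, and $\bar\p^{-\theta_p(z)}$ otherwise.
\item At a ramified prime $\p$, let $z_i\in\{0,1\}$ have the parity of $v_\p(x_i)$. The factor of $\fb_p$ is $\p^{|\theta_p(z)|}$. Inert primes do not occur.
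\item We put $\tau_p=\theta_p(\tau(x_1),\tau(x_2),\tau(x_3))$.
\end{itemize}
Let $b_p=\norm\fb_p$. Since $|\langle m_i,u\rangle|\le\varphi(u)$, a comparison place by place gives
\begin{equation}\label{eq:compare}
\prod_pb_p\ \text{ divides }\ \fn(x),\qquad \fn(x)\exp\sum_p|\tau_p|\le H(x).
\end{equation}
This is the only use of the assumption that the $m_i$ are reduced.

Write $\fb^{[j]}=\fb^j$ for $j\geq0$ and $\fb^{[j]}=\bar\fb^{-j}$ for $j<0$. Let $\xi_a$ be a primitive element of $\Ok$ in $x^a\Q^\times$. By construction,
\begin{equation}\label{eq:relation}
\prod_p\fb_p^{[a\cdot p]}=j_a\xi_a\Ok,\qquad\tau(\xi_a)=\sum_p(a\cdot p)\tau_p
\end{equation}
for some positive integer $j_a$. If $a$ is a standard basis vector, then $j_a=1$ by the sign property of $\theta_p$.

We now fix the integer parts of the $\tau_p$, and powers of two $A_p$ with
\[
A_p/2<b_pe^{|\tau_p|}\le A_p.
\]
If $H(x)\le B$, then $\prod A_p\ll B$, and there are $O(B^\ve)$ choices for these data. Let $\cS$ be the set of tuples $(k,(\fb_p)_p)$ that arise from nondegenerate points with the given data. We assume $\cS\neq\emptyset$. For $0<\max|a_i|\le2$ the number $\xi_a$ is irrational, so \eqref{eq:primitive} and \eqref{eq:relation} give
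\begin{equation}\label{eq:size}
D\le4\prod_pA_p^{|a\cdot p|}.
\end{equation}
Taking $a=(1,0,0)$ shows that $D\ll B$. In particular, all divisor functions below are $O(B^\ve)$.

By \eqref{eq:compare}, an element of $\cS$ leaves $O(B/\prod A_p)$ values for $\fn(x)$. In view of Lemma~\ref{lem:trivial}, Proposition~\ref{prop:large} follows from
\begin{equation}\label{eq:goal}
\#\cS\ll B^\ve D^{-\eta}\prod_pA_p.
\end{equation}
This is trivial for bounded $D$, so we take $D$ large. Write $A_p=D^{t_p}$ and call $t_p\geq0$ the \emph{weight} of $p$. The weight of a subset of $\cP$ is the sum of the weights of its points. By \eqref{eq:size},
\begin{equation}\label{eq:weights}
\sum_p|a\cdot p|\,t_p\geq0.99\qquad\text{for }a\in\Z^3\text{ with }0<\max|a_i|\le2.
\end{equation}

\subsection{Heavy planes}
A \emph{plane} is one of the $13$ sets $\Pi_a=\{p\in\cP:a\cdot p=0\}$ with $a\in\cP$. Up to signed permutations of the coordinates and signs of the points, there are three kinds:
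\[
\begin{array}{ll}
a=(0,0,1):& u=(1,0,0),\ v=(0,1,0),\ u+v,\ u-v;\\
a=(1,-1,0):& u=(1,1,0),\ v=(0,0,1),\ u+v,\ u-v;\\
a=(1,1,1):& (1,-1,0),\ (1,0,-1),\ (0,1,-1).
\end{array}
\]
We call $u\pm v$ the \emph{corners} of the first two. A point $p$ is \emph{visible} if $t_p\geq\eta$. A plane is \emph{heavy} if it has weight at least $\frac12+3\eta$ and contains two visible points.

\begin{lem}\label{lem:heavy}
If some plane is heavy, then \eqref{eq:goal} holds.
\end{lem}
\begin{proof}
Let $\Pi=\Pi_a$ be heavy and put $V=\prod_{p\notin\Pi}A_p$. We first count the tuples $(k,(\fb_p)_{p\notin\Pi})$. Since $|a\cdot p|\le3$, \eqref{eq:relation} shows that $\prod_{p\notin\Pi}b_p$ is a multiple of $c(\xi_a)$ and is at most $Ve^{-|\tau(\xi_a)|/3}$. So $\|\xi_a\|\le V$, and a given pair $(k,\xi_a)$ allows $O(B^\ve V/\|\xi_a\|)$ tuples. Lemma~\ref{lem:average} and dyadic summation bound the number of tuples by $O(B^\ve V\sqrt D)$.

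Fix one of them, and put $\mu(t)=\min\{t,\frac12\}$. For $j\le2$ and norms up to $D^t$, the bound of Lemma~\ref{lem:class} is $O(B^\ve D^{t-\mu(t)})$. We note that
\begin{equation}\label{eq:mu}
\mu(t)+\mu(t')\geq\tfrac12+\eta\quad\text{if }t,t'\geq\eta\text{ and }t+t'\geq\tfrac12+\eta.
\end{equation}
In each application of Lemma~\ref{lem:class} below, the condition on $\tau$ holds by \eqref{eq:relation}, because the integer parts of the $\tau_p$ are fixed.

Suppose that $\Pi$ has a visible point $p$ that is not a corner. By the list above, some coordinate, say the $i$-th, vanishes at $p$ and is $\pm1$ at the other points of $\Pi$. Apply \eqref{eq:relation} to the $i$-th basis vector. It shows that $\prod_{p'\in\Pi\smallsetminus\{p\}}\fb_{p'}^{[p'_i]}$ is primitive and is counted by Lemma~\ref{lem:class} with $j=1$. This product determines its factors up to $O(B^\ve)$ choices. We then count $\fb_p$ in the same way, using a coordinate that does not vanish at $p$. Here \eqref{eq:mu} applies to $t_p$ and the weight of $\Pi\smallsetminus\{p\}$.

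Otherwise the visible points of $\Pi$ are its two corners, and together they have weight at least $\frac12+\eta$. Choose the ideals at $u$ and $v$ freely. There is $a'\in\Z^3$ with $a'\cdot u=a'\cdot v=1$. Using \eqref{eq:relation} for $\pm a'$, we count the ideal at $u+v$ by Lemma~\ref{lem:class} with $j=2$. We then count the ideal at $u-v$ with $j=1$. Again \eqref{eq:mu} applies.

In both cases there are $O(B^\ve D^{-1/2-\eta}\prod_{p\in\Pi}A_p)$ choices for $(\fb_p)_{p\in\Pi}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{lem}\label{lem:light}
If no plane is heavy, then every plane has weight at most $\frac12+6\eta$.
\end{lem}
\begin{proof}
The visible points span $\R^3$. Otherwise they would all be orthogonal to the cross product $a$ of two points of $\cP$, and \eqref{eq:weights} would give $0.99\le13\cdot6\eta$, which is false.

Suppose that a plane has weight greater than $\frac12+6\eta$. It has at most four points, and only one of them is visible. That point $p$ has $t_p>\frac12+3\eta$. Hence no other visible point shares a plane with $p$.

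The cross product of two distinct points of $\cP$ is a multiple of an element of $\cP$, unless the points are orthogonal and of types $2$ and $3$. So $p$ has type $2$ or $3$, and all other visible points lie in $\Pi_p$. There are at least two of them.

By symmetry we may take $p=(1,1,0)$ or $p=(1,1,1)$. In the first case, \eqref{eq:weights} with $a=(0,0,1)$ gives $\sum_{p'\neq p}t_{p'}\geq0.99$. In the second case, add \eqref{eq:weights} for $a=(1,-1,0)$, $(1,0,-1)$ and $(0,1,-1)$. This gives $4\sum_{p'\ne p}t_{p'}\geq2.97$. In either case $\Pi_p$ has weight at least $0.74-12\eta>\frac12+3\eta$. So $\Pi_p$ is heavy, a contradiction.
\end{proof}

\subsection{Eliminating the discriminant}
Let $s_j$ be the total weight of the points of type $j$.

\begin{lem}\label{lem:conic}
We have
\[
\#\cS\ll B^\ve\Bigl(D^{(s_1+2s_2+s_3-3)/2}+D^{(7s_1+8s_2+9s_3-15)/12}\Bigr)\prod_pA_p.
\]
\end{lem}
\begin{proof}
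For each element of $\cS$ choose a point $x$ that gives rise to it. Let $\xi_i=(f_i+y_i\sqrt{\Delta_k})/2$ be a primitive element of $x_i\Q^\times$. Below, $(i,j,l)$ runs over the cyclic permutations of $(1,2,3)$.

Let $b$ be the product of the $b_p$ of type $3$. Let $v_i$ be the product of the two $b_p$ with support $\{j,l\}$. Let $u_i$ be the $b_p$ with support $\{i\}$, multiplied by the sign of $\norm\xi_i$. By \eqref{eq:relation},
\begin{equation}\label{eq:system}
f_i^2=\Delta_ky_i^2+4bg_i,\qquad g_i:=u_iv_jv_l.
\end{equation}
We have $\gcd(y_i,g_i)=1$ by \eqref{eq:primitive}. We also have $\gcd(v_i,g_i)=1$, because the supports that occur at any one prime are nested. With $W_i^2:=4\prod_{p_i\neq0}A_p$, \eqref{eq:primitive} gives $|f_i|\le W_i$ and $1\le|y_i|\le W_i/\sqrt D$. Put $\sigma:=s_1+2s_2+3s_3$, so that $W:=W_1W_2W_3=8D^{\sigma/2}$.

\emph{The conic.} Let $q_i:=y_j^2g_l-y_l^2g_j$. Then $4bq_i=(y_jf_l-y_lf_j)(y_jf_l+y_lf_j)$. This is nonzero, because $x_j/x_l$ and $x_jx_l$ are irrational. The vector $(q_i)$ is the cross product of $(y_i^2)$ and $(g_i)$, so
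\begin{equation}\label{eq:three}
\sum q_ig_i=\sum q_iy_i^2=\sum q_if_i^2=0.
\end{equation}
Let $q_0=\gcd(q_1,q_2,q_3)$. By \eqref{eq:three}, $\gcd(q_j,q_l)$ divides $q_ig_i$ and $q_iy_i^2$, and hence $q_i$. So the $q_i/q_0$ are pairwise coprime.

Clearly $v_i\mid q_i$. A prime factor of $v_i$ divides $g_j$, but it divides neither $y_j$ nor $g_i$. So it does not divide $q_l=y_i^2g_j-y_j^2g_i$, and $\gcd(v_i,q_0)=1$. Therefore $q_i/q_0=v_iw_i$ with nonzero integers $w_i$, and \eqref{eq:three} becomes
\begin{equation}\label{eq:conic}
\sum w_iu_i=0,\qquad\sum w_iv_iy_i^2=0,\qquad\sum w_iv_if_i^2=0.
\end{equation}

The triples $u,v,y$ determine $w$. Suppose that the point $(f_1:f_2:f_3)$ is given as well. Since $(y_i^2)$ and $(g_i)$ are linearly independent, \eqref{eq:system} determines $(\Delta_k,b)$ up to a common rational square. This fixes $k$, then $b$, and then the ideals $\fb_p$ up to $O(B^\ve)$ choices. By (C), each $(u,v,y)$ therefore accounts for
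\begin{equation}\label{eq:fibre}
\ll B^\ve\Bigl(1+\bigl(W/|v_1v_2v_3w_1w_2w_3|\bigr)^{1/3}\Bigr)
\end{equation}
elements of $\cS$.

\emph{Summing over the conics.} Confine each of $|u_i|,v_i,|y_i|,|w_i|$ to a dyadic interval. Let $E,V,Y,R$ be the sizes of $|u_1u_2u_3|$, $v_1v_2v_3$, $|y_1y_2y_3|$, $|w_1w_2w_3|$. Then
\[
E\ll D^{s_1},\qquad V\ll D^{s_2},\qquad Y\ll D^{(\sigma-3)/2}.
\]
Trivially there are $O(EVY)$ triples $(u,v,y)$.

For a second bound, choose $u$ first. By the first equation in \eqref{eq:conic}, the two smallest $w_i$ determine the third. So there are $O(R^{2/3})$ choices for $w$. Next choose $(v_i,y_i)$ for the two indices with the smallest $v_i|y_i|$, in $O((VY)^{2/3})$ ways. The second equation in \eqref{eq:conic} determines $v_iy_i^2$ for the remaining index. This bounds the number of triples by $O(B^\ve E(RVY)^{2/3})$.

The geometric mean of the two bounds is $O(B^\ve ER^{1/3}(VY)^{5/6})$. We use the trivial bound for the first term of \eqref{eq:fibre} and the geometric mean for the second. The result is
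\[
\ll B^\ve\bigl(EVY+EV^{1/2}Y^{5/6}W^{1/3}\bigr)
\ll B^\ve\bigl(D^{s_1+s_2+(\sigma-3)/2}+D^{s_1+s_2/2+7\sigma/12-5/4}\bigr).
\]
Since $\prod A_p=D^{s_1+s_2+s_3}$, this is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By Lemmas~\ref{lem:heavy} and~\ref{lem:light}, it remains to prove \eqref{eq:goal} when every plane has weight at most $\vartheta/2$, where $\vartheta=1+12\eta=1.048$. Add these inequalities over the $3$, $6$ and $4$ planes $\Pi_a$ with $a$ of type $1$, $2$ and $3$. This gives
\[
2s_1+s_2\le\tfrac32\vartheta,\qquad2s_1+s_2+3s_3\le3\vartheta,\qquad s_2\le\vartheta.
\]
Combining them with the coefficients $(\frac16,\frac13,\frac32)$, and then with $(\frac12,3,\frac92)$, we find
\[
s_1+2s_2+s_3\le\tfrac{11}4\vartheta=2.882,\qquad7s_1+8s_2+9s_3\le\tfrac{57}4\vartheta=14.934.
\]
So both exponents in Lemma~\ref{lem:conic} are at most $-0.0055<-\eta$.
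\end{proof}

\section{Proof of Theorems \ref{thm:uniform} and \ref{thm:main}}\label{sec:proofs}

Let $\|P\|$ be the largest absolute value of a coefficient of the polynomial $P$.

\begin{lem}\label{lem:interpolate}
Let $D\geq1$ and $0<\eta_0\le1$. Consider at most $2D$ nonnegative functions $F_k$, and polynomials $Q_k$ of degree $<N$. Suppose that for all $B\geq1$ and $\ve>0$,
\[
F_k(B)=BQ_k(\log B)+O(D^AB^{1-\delta}),\qquad\sum_kF_k(B)\ll B^{1+\ve}(D^{-\eta_0}+B^{-\eta_0}).
\]
Then $\sum_k\|Q_k\|\ll D^{-\eta_0/2}$, and $\sum_k|F_k(B)-BQ_k(\log B)|\ll B^{1-\delta'}$ for some $\delta'>0$. Neither $\delta'$ nor the implied constants depend on $D$.
\end{lem}
\begin{proof}
Let $B_0=D^{A_0}$ with $A_0=1+2(A+2)/\delta$. For $B\geq B_0$ the errors add up to $O(D^{-1}B^{1-\delta/2})$, as required.

Taking $B=e^jB_0$ for $0\le j<N$, we get $\sum_k|Q_k(\log B_0+j)|\ll D^{-\eta_0+\ve}$. Lagrange interpolation gives the bound for $\sum_k\|Q_k\|$.

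For $B\le B_0$ we have $D\geq B^{1/A_0}$. So $\sum_kF_k(B)$ and $\sum_kB|Q_k(\log B)|$ are both $O(B^{1+\ve-\eta_0/(2A_0)})$.
\end{proof}

We now prove the estimates in the two theorems. The degrees and leading coefficients are determined in Proposition~\ref{prop:peyre}.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Apply Lemma~\ref{lem:interpolate} to the single function $\cN_k$, with $D=|\Delta_k|$ and $\eta_0=1/(2Nd)$. Its hypotheses hold by Proposition~\ref{prop:coset} and Lemma~\ref{lem:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each power of two $D$, apply Lemma~\ref{lem:interpolate} with $\eta_0=\eta$ to the functions $\cN_k^\circ$ with $D\le|\Delta_k|<2D$. Its hypotheses hold by Propositions~\ref{prop:degenerate} and~\ref{prop:large}. It follows that $\sum_{|\Delta_k|\geq D}\|P_k^\circ\|\ll D^{-\eta/2}$, so $\sum_kP_k^\circ$ converges absolutely.

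The ranges with $D\ll B$ contribute $O(B^{1-\delta'}\log2B)$ to the sum of the errors. In the other ranges $\cN_k^\circ(B)=0$, and their total contribution is $O(B^{1-\eta/2}(\log2B)^N)$.
\end{proof}

\section{Compatibility with Peyre's conjecture}\label{sec:peyre}

For the toric metric, the local Tamagawa volume of $X$ is $2^n\#\Sigma_{max}$ at a real place and $(2\pi)^n\#\Sigma_{max}$ at a complex place \cite[Proposition 9.16]{Sal}. The density at a finite place is $\#X(\mathbb F_\p)\norm\p^{-n}$. Since $X$ is split and satisfies weak approximation, \eqref{eq:constant} is Peyre's constant. For imaginary quadratic $k$ it is the constant found in \cite{Pie}.

\begin{prop}\label{prop:peyre}
If $S\neq T$, then $\deg P_{\gamma S}<r-1$. The polynomials $P_k$ and $P_k^\circ$ have degree $r-1$ and leading coefficient \eqref{eq:constant}.
\end{prop}
\begin{proof}
Fix $k$ and $\gamma$, and keep the notation from the proof of Proposition~\ref{prop:coset}. For small real $z>0$ let $\hat f(z)=\int f(L)e^{-zL}dL$. If $P_{\gamma S}=\sum a_jL^j$, then $\hat f(z)=\sum j!\,a_jz^{-j-1}+O(1)$. So it suffices to compute $\lim_{z\to0}z^r\hat f(z)$. By \eqref{eq:sandwich}, $\hat f(z)=e^{O(\lambda)}\hat f_\lambda(z)$. By \eqref{eq:poisson} and \eqref{eq:G},
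\begin{equation}\label{eq:laplace}
(1+z)\hat f_\lambda(z)=\Bigl(\frac{w_k}{2\pi h_kR_k}\Bigr)^s\sum_\psi\int_{\R^s}\frac{W_\psi(z,iy)G_\psi(z,iy)}{\prod_{\rho\in\Sigma_S}(z+i\langle y,n_\rho\rangle)}\,dy.
\end{equation}
For fixed $\lambda$ the numerator decays rapidly in $y$ and $\psi$.

Let $S\neq T$, and let $r_S$ be the dimension of the space of linear relations among the $n_\rho$ with $\rho\in\Sigma_S$. The relations among all the $n_\rho$ form a space of dimension $r$. As the fan is complete, one of them has only positive coefficients, so $r_S<r$. In \eqref{eq:laplace}, keep the denominators of a maximal independent subset of $\Sigma_S$, and bound the absolute values of the others from below by $z$. This gives $\hat f_\lambda(z)\ll z^{-r_S}|\log z|^n$, so the limit is $0$. The first claim follows. By the proof of Proposition~\ref{prop:degenerate}, it implies $\deg(P_k-P_k^\circ)<r-1$.

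Now let $S=T$ and $\gamma=1$. We first show that $\prod_\rho(1+|\langle y,n_\rho\rangle|)^{-1}$ is integrable. Given $y$, choose a basis $J$ among the $n_\rho$ greedily, in order of increasing $|\langle y,n_\rho\rangle|$. The hyperplane spanned by its first $n-1$ members misses at least two rays. So some $n_\rho\notin J$ has $|\langle y,n_\rho\rangle|\gg|y|$. The product is therefore $\ll\sum_J\prod_{n_\rho\in J}(1+|\langle y,n_\rho\rangle|)^{-1-1/n}$, which is integrable.

Replace $y$ by $zy$ in \eqref{eq:laplace} and apply dominated convergence. If $\psi\neq1$, then some $\psi_\rho\neq1$, and so $G_\psi(0,0)=0$. Moreover $W_1(0,0)=1$. Letting $z\to0$ and then $\lambda\to0$, we obtain
\[
\lim_{z\to0}z^r\hat f(z)=\Bigl(\frac{w_k}{h_kR_k}\Bigr)^nG_1(0,0)\cdot\frac1{(2\pi)^n}\int_{\R^n}\frac{dy}{\prod_\rho(1+i\langle y,n_\rho\rangle)}.
\]
By Fourier inversion, the last factor is the integral of $e^{-\sum t_\rho}$ over the cone $\{t\in\R^N_{\geq0}:\sum t_\rho n_\rho=0\}$. This is the dual of the effective cone, so the integral equals $(r-1)!\,\alpha(X)$.

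Finally, $\int_{T_{*\R}}e^{-\varphi(u)}du=\#\Sigma_{max}$. For $q=\norm\p$, summing over the cones $\sigma$ of the fan gives
\[
(1-q^{-1})^n\sum_{u\in T_*}q^{-\varphi(u)}=q^{-n}\sum_\sigma(q-1)^{n-\dim\sigma}=q^{-n}\#X(\mathbb F_\p).
\]
Hence $G_1(0,0)=\varrho_k^N\kappa_k(\#\Sigma_{max})^{r_1+r_2}$. The class number formula now yields \eqref{eq:constant}.
\end{proof}

\end{document}
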